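\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bB}{\mathbb B}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{The Calabi flow with bounded initial metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen conjectured that the Calabi flow starts from every $C^{1,1}$ K\"ahler potential and is smooth at small positive times. We disprove this in every complex dimension $n\ge10$, with an initial metric uniformly equivalent to a smooth one. The flow we construct has singular times accumulating at zero. It is built from a shrinking profile whose existence is proved in a recent preprint of OpenAI. In the positive direction, we replace the smallness assumption of He and Zeng by a condition on the volume form alone, which allows metrics with arbitrarily large discontinuities. We also prove the conjecture in complex dimension one.
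\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed K\"ahler manifold of complex dimension $n$, and write $\omega_\varphi=\omega+\sqrt{-1}\partial\bar\partial\varphi$. In his search for canonical metrics in $[\omega]$, Calabi \cite{Ca} proposed the fourth order parabolic equation
\begin{equation}\label{flow}
\partial_t\varphi=R_\varphi-\underline R ,
\end{equation}
where $R_\varphi$ is the scalar curvature of $\omega_\varphi$ and $\underline R$ is its average. Smooth initial potentials give smooth solutions for a short time. This paper concerns the following conjecture, recorded in \cite[Conjecture 1.2]{HZ}.

\begin{conj}[Chen]\label{conj}
Every $C^{1,1}$ K\"ahler potential is the initial value of a short time solution of \eqref{flow} which is smooth for $t>0$.
\end{conj}

Chen--He \cite{CH} treated $C^{3,\alpha}$ potentials, and He \cite{He} lowered the regularity to $C^{2,\alpha}$. He--Zeng \cite{HZ} obtained a solution whenever $(1-\delta)\omega<\omega_{u_0}<(1+\delta)\omega$ for a small dimensional $\delta$, hence from all continuous metrics. To our knowledge this is the strongest earlier result without symmetry. Huang \cite{Hu} proved smoothing for invariant weak metrics on two dimensional complex tori. The weak flow of Streets \cite{St} and Berman--Darvas--Lu \cite{BDL} exists for much rougher data, but that theory gives no smoothness. Recently, \cite{OA} disproved Chen's other conjecture, on long time existence, by a finite time singularity on $\CP^{10}$. That example has smooth initial data, so it satisfies Conjecture \ref{conj}.

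Our first result removes the requirement that $\omega_{u_0}$ be close to a continuous metric. With balls and distances measured by $\omega$, set
\[
\osc(u_0)=\limsup_{s\to0}\ \sup_{d(p,q)\le s}\left|\frac{\int_{B_s(p)}\omega_{u_0}^n}{\int_{B_s(p)}\omega^n}-\frac{\int_{B_s(q)}\omega_{u_0}^n}{\int_{B_s(q)}\omega^n}\right| .
\]

\begin{thm}\label{exist}
For every $\Lambda\ge1$ there is $\delta=\delta(n,\Lambda)>0$ with the following property. Suppose that $\partial\bar\partial u_0\in L^\infty(M)$,
\[
\Lambda^{-1}\omega\le\omega_{u_0}\le\Lambda\omega,\qquad \osc(u_0)<\delta .
\]
Then for some $T>0$ there is a unique solution $\varphi\in C^\infty(M\times(0,T])$ of \eqref{flow} which tends to $u_0$ in $C^{1,\gamma}$, for all $\gamma<1$, as $t\to0$. It satisfies $(2\Lambda)^{-1}\omega\le\omega_\varphi\le2\Lambda\omega$ and
\[
\limsup_{t\to0}t^{k/4}\|\nabla^k\omega_{\varphi(t)}\|_{C^0}\le C(n,\Lambda,k),\qquad k\ge1 .
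\]
These upper limits vanish if $\osc(u_0)=0$.
\end{thm}

\begin{rmk}
Taking $\Lambda=2$ recovers the existence theorem of \cite{HZ}. The hypothesis also holds for every bounded, uniformly positive metric whose volume form is continuous or has vanishing mean oscillation. It allows large discontinuities as well. There are sets $S\subset\R/\mathbb Z$ with $0<|S|<1$ whose densities in adjacent intervals of length $s$ differ by $o(1)$ as $s\to0$ (Kahane and Hungerford; see \cite{NS}). Multiply the flat metric of $\C/\mathbb Z^2$ by $1+A\mathbf 1_S(\operatorname{Re}z)$. The result has $\osc=0$ for every $A>0$, and for large $A$ it is far in $L^\infty$ from every continuous metric. For the pseudo-Calabi flow, a smallness condition on the volume form appears in \cite{CT}.
\end{rmk}

The main result is that the condition on $\osc(u_0)$ cannot be dropped. Here $d_2$ denotes the Mabuchi distance.

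\begin{thm}\label{counter}
Let $M=\CP^{10}\times Y$, where $Y$ is any closed K\"ahler manifold, possibly a point. Let $\omega$ be the product of the Fubini--Study metric and a K\"ahler metric on $Y$. There is $u_0\in C^{1,1}(M)$, smooth away from one fibre $\{p\}\times Y$, such that $C^{-1}\omega\le\omega_{u_0}\le C\omega$ and the following holds. For no $T>0$ does \eqref{flow} have a smooth solution on $M\times(0,T)$ tending to $u_0$ uniformly, or even in $d_2$, as $t\to0$.

More precisely, there are times $t_k\downarrow0$, a constant $a_*>0$, and $\varphi\in C^0(M\times[0,t_1])$ with $\varphi(0)=u_0$, which is a smooth solution on each interval $(t_{k+1},t_k)$ and satisfies
\[
R_{\varphi(t)}\sim a_*(t_k-t)^{-1/2}\quad\text{on }\{p\}\times Y\text{ as }t\uparrow t_k .
\]
In particular Conjecture \ref{conj} is false in every dimension $n\ge10$.
\end{thm}

\begin{thm}\label{surface}
If $n=1$, every potential in the finite energy class $\mathcal E^2$ is the $d_2$-limit at $t=0$ of a unique smooth solution of \eqref{flow} on $M\times(0,\infty)$. This includes all $C^{1,1}$ potentials with $\omega_{u_0}\ge0$.
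\end{thm}

\begin{rmk}
Theorem \ref{counter} uses the existence of the shrinking profile of \cite{OA}, quoted as Theorem \ref{profile}. That preprint proves it with computer assistance, and we have not repeated the computation. Theorems \ref{exist} and \ref{surface} do not depend on it. We do not decide Conjecture \ref{conj} for $2\le n\le9$.
\end{rmk}

To prove Theorem \ref{counter} we place truncated copies of the profile around one point, at scales tending to zero. A copy becomes singular only if finitely many parameters are correctly chosen. Its turn comes after all smaller copies have become singular, so the flow must be controlled through each singularity and then brought back to a nearly flat state. We do this by opening the conical singularity slowly, over many scales. The key is an a priori estimate for expanding solutions coming out of cones of arbitrary angle (Lemma \ref{expander}). Brouwer's theorem then selects the parameters simultaneously.

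The auxiliary sphere of Section \ref{reduction} and the use of a spectral splitting at the profile appear in \cite{OA}. Topological selection of unstable modes is classical in blow-up theory \cite{MZ}, and expanders were used to resolve conical singularities of Ricci flow in \cite{GS}. The small data argument in Section \ref{short} follows \cite{KL,HZ}.

Section \ref{prelim} collects standard facts, and Section \ref{short} proves Theorem \ref{exist}. In Section \ref{inv} we study invariant solutions on $\CP^{10}$: first the initial value problem for nearly conical data, then the nonhomogeneous linearized problem. Theorems \ref{counter} and \ref{surface} are proved in Sections \ref{fail} and \ref{curves}.

\section{Preliminaries}\label{prelim}

\subsection{Distance and uniqueness}
The $d_2$-completion of the smooth K\"ahler potentials is $\mathcal E^2$. It contains the bounded $\omega$-plurisubharmonic functions, and by \cite{Da},
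\begin{equation}\label{darvas}
d_2(\varphi,\psi)^2\ \text{ is comparable to }\ \int_M|\varphi-\psi|^2(\omega_\varphi^n+\omega_\psi^n).
\end{equation}
Thus uniform convergence implies $d_2$-convergence. The distance between two smooth solutions of \eqref{flow} is nonincreasing \cite{CC}, which immediately gives the following.

\begin{lem}\label{unique}
Let two $d_2$-continuous paths $[0,T)\to\mathcal E^2$ have the same initial value. If both are smooth solutions of \eqref{flow} outside a set of times with no accumulation point in $(0,T)$, then they coincide.
\end{lem}

\subsection{Regularity}
We use the classical local Schauder estimates for fourth order parabolic equations \cite{Ei,Fr}, in scale invariant form. A backward cylinder of radius $r$ has duration $r^4$. On a smaller cylinder, the $C^{4+\alpha,1+\alpha/4}$ norm of a solution is bounded by its supremum and the H\"older norm of the right side. If the cylinder is cut off by the initial time, one adds the $C^{4,\alpha}$ norm of the initial value. Higher derivatives are estimated in the same way.

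\begin{lem}\label{liouville}
A closed $(1,1)$-form on $\C^n$ with measurable coefficients, uniformly equivalent to the Euclidean form and of constant determinant, has constant coefficients.
\end{lem}

Indeed, its local potentials lie in every $W^{2,p}$, so they are smooth by \cite{BD}. The smooth case is the Liouville theorem of Riebesehl--Schulz \cite{RS}.

\section{Short time existence of the Calabi flow}\label{short}

Let $u_\eps=e^{\eps^2\Delta}u_0$, where $\Delta$ is the Laplace--Beltrami operator of $\omega$. Then $\omega_{u_\eps}$ is the Hodge heat flow of $\omega_{u_0}$ at time $\eps^2$. By the Weitzenb\"ock formula it differs by $O(\eps^2)$ from the heat flow of the connection Laplacian, which preserves the bounds on $\omega_{u_0}$. So $\frac2{3\Lambda}\omega\le\omega_{u_\eps}\le\frac{3\Lambda}2\omega$ for small $\eps$. We shall propagate the inequalities
\begin{equation}\label{boot}
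(2\Lambda)^{-1}\omega<\omega_\varphi<2\Lambda\omega,\qquad \sum_{k=1}^4t^{k/4}|\nabla^k\omega_\varphi|<\eta\le1 .
\end{equation}
In holomorphic coordinates the evolving metric satisfies
\[
\partial_tg_{i\bar j}+g^{p\bar q}g^{k\bar l}\partial_p\partial_{\bar q}\partial_k\partial_{\bar l}g_{i\bar j}=\Psi_{i\bar j}(g,\partial g,\partial^2g,\partial^3g).
\]
Under \eqref{boot}, the coefficients and the right side have scale invariant H\"older bounds, by interpolation. Schauder estimates then bound every $t^{k/4}|\nabla^k\omega_\varphi|$. As $t\to0$ these bounds depend only on $n,\Lambda,k$. In particular a smooth solution can be continued as long as \eqref{boot} holds.

\begin{prop}\label{apriori}
For every sufficiently small $\eta$, depending on $n$ and $\Lambda$, there is $\delta(n,\Lambda,\eta)>0$ with the following property. For $u_0$ as in Theorem \ref{exist} there is $T>0$ such that, for all small $\eps$, the flow from $u_\eps$ satisfies \eqref{boot} on $[0,T]$.
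\end{prop}

\begin{proof}
Suppose the assertion fails for data $(M_i,\omega_i,u^i)$ with $\osc(u^i)<1/i$. Then there are $\eps_i$ and a first time $T_i>0$ at which the flow $\varphi_i$ from $u^i_{\eps_i}$ reaches equality in \eqref{boot}, say at $p_i$. For each $i$ we may take $\lambda_i=\max(\eps_i,T_i^{1/4})$ as small as we wish. We arrange that $(M_i,\lambda_i^{-2}\omega_i,p_i)$ converges smoothly to $\C^n$ in holomorphic coordinates, and that the supremum defining $\osc(u^i)$ is at most $2/i$ for $s\le i\lambda_i$. We pass to subsequences freely.

The forms $\lambda_i^{-2}\omega_{u^i}$ converge weakly to a form $\alpha$ with eigenvalues in $[\Lambda^{-1},\Lambda]$. Suitable local potentials converge uniformly, so the volume forms converge weakly to $\alpha^n$ by \cite{BT}. Hence $\det\alpha$ has the same average on any two balls of equal radius. By Lebesgue differentiation it is constant, and by Lemma \ref{liouville} so is $\alpha$.

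The rescaled Hodge heat flows converge to the bounded Euclidean heat flow from $\alpha$, which is $\alpha$ itself. The convergence is smooth at positive times, and weak uniformly down to time zero. It follows that the initial metrics of $\varphi_i$, rescaled to length $T_i^{1/4}$, converge weakly to $\alpha$. This is immediate if $\eps_i\le T_i^{1/4}$. Otherwise it follows from the locally uniform convergence at length $\eps_i$.

The rescaled flows therefore converge, smoothly for $0<t\le1$, to $g=\alpha+\sqrt{-1}\partial\bar\partial v$. Here $\partial_tv=R(g)$ and
\[
m:=\sup t^{-1/2}|v|\le C\eta ,
\]
because \eqref{boot} gives $|R(g)|\le C\eta t^{-1/2}$. Constants now depend only on $n,\Lambda$. Regard the equation as the linear equation
\[
\partial_tv+g^{i\bar j}g^{k\bar l}v_{i\bar jk\bar l}=g^{-3}*\partial g*\partial^3v .
\]
Schauder estimates give $|\partial^kv|\le Cmt^{(2-k)/4}$ for $k\le4$. Consequently
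\[
|\partial_tv+\Delta_\alpha^2v|\le Cm^2t^{-1/2},\qquad \Delta_\alpha=\alpha^{i\bar j}\partial_i\partial_{\bar j}.
\]
The biharmonic heat kernel has constant $L^1$ norm, so Duhamel's formula yields $m\le Cm^2\le C\eta m$. For small $\eta$ we get $v=0$ and $g=\alpha$. This contradicts the equality at $(p_i,T_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Fix $\eta$ and let $\eps\to0$. A subsequence converges smoothly for $t>0$ to a solution with the stated bounds and with $|\varphi(t)-u_0|\le C\sqrt t$. Since $\partial\bar\partial\varphi$ is bounded, $\varphi(t)\to u_0$ in $C^{1,\gamma}$. Lemma \ref{unique} gives uniqueness. If $\osc(u_0)=0$, Proposition \ref{apriori} applies for every small $\eta$ and produces the same solution. This proves the last assertion for $k\le4$, and interpolation proves it for $k>4$.
\end{proof}

\section{Invariant solutions on projective space}\label{inv}

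In this section and the next, $n=10$.

\subsection{The scalar equation}\label{reduction}
The following reduction is taken from \cite[Section 2]{OA}. Let $\omega$ be the Fubini--Study form and $p$ the origin of $\C^n\subset\CP^n$. A $U(n)$-invariant potential has the form
\[
\varphi=\Phi(\log|z|^2)-\log(1+|z|^2).
\]
Let $U(x)$, $0\le x\le1$, be the Legendre transform of $\Phi$, so that $x=\Phi'$. For $\varphi=0$ it is $U_*=x\log x+(1-x)\log(1-x)$. Write
\[
U''=\frac1{x(1-x)h},\qquad h=1+x(1-x)f .
\]
If $U-U_*\in C^\infty[0,1]$ and $h>0$, then $\varphi$ is a smooth K\"ahler potential. Equation \eqref{flow} becomes
\begin{equation}\label{Uflow}
\partial_tU=\underline R-R_\varphi=x^{1-n}\big(x^{n+1}(1-x)^2f\big)'',\qquad \underline R=n(n+1).
\end{equation}
Two differentiations in $x$ give
\begin{equation}\label{sphere}
\partial_tf+h^2\cP f=0,\qquad \cP f=\big(x^{1-n}(x^{n+1}(1-x)^2f)''\big)''.
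\end{equation}
Regard functions of $x$ as functions on the unit sphere $\Sigma\subset\R^{24}\times\R^6$, with $x=|y|^2$ and $y\in\R^{24}$. Then
\[
\cP=(-\tfrac14\Delta_\Sigma+n+3)(-\tfrac14\Delta_\Sigma+2n+4).
\]
So \eqref{sphere} is a quasilinear parabolic equation on a closed manifold, and $\cP$ is positive and self-adjoint.

The flat model is the equation for radial functions on $\R^{24}$,
\begin{equation}\label{model}
\partial_tf+h^2B^2f=0,\qquad h=1+xf,\qquad B=\tfrac14\Delta_{\R^{24}},
\end{equation}
where $B^2f=(x^{1-n}(x^{n+1}f)'')''$. If $f$ solves \eqref{sphere}, then its \emph{rescaling at scale $r$},
\begin{equation}\label{rescale}
\hat f(x,t)=-r+r(1-rx)^2f(rx,t_0+r^2t),
\end{equation}
solves \eqref{model} for $x<1/r$, with $\hat h=(1-rx)h(rx,t_0+r^2t)$. Solutions are always invariant and have $h>0$. We write $D=x\partial_x$, and $\nabla$ for differentiation on $\Sigma$ or $\R^{24}$.

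\begin{thm}[{\cite[Section 3, ``Shrinking profile'']{OA}}]\label{profile}
There are $c_*>0$ and $H\in C^\infty[0,\infty)$, bounded above and away from zero, with $H(0)=1$, $H'(0)<0$, and $D^j(H-c_*)=O(x^{-2})$ at infinity for all $j$, such that
\[
\bar f(x,\tau)=\frac1{\sqrt{1-\tau}}F\Big(\frac x{\sqrt{1-\tau}}\Big),\qquad F(x)=\frac{H(x)-1}x,
\]
solves \eqref{model} for $\tau<1$.
\end{thm}

We set $\bar h=1+x\bar f$. Note that $|\nabla^j\bar f|\le C_j(x+\sqrt{1-\tau})^{-1-j/2}$.

\subsection{Weighted estimates and uniqueness}
For a weight $\rho>0$, define the pointwise quantity
\[
\cN_\rho(f)=h+h^{-1}+\sum_{j=0}^4\rho^{1+j/2}|\nabla^jf| .
\]
It increases with $\rho$. Near $\{x=0\}$, dilations of $\Sigma$ converge to $\R^{24}\times\R^5$. Therefore, on regions where $x$, $\rho$ and $\cN_{r\rho}(f)$ are bounded, $\cN_\rho(\hat f)-\cN_{r\rho}(f)\to0$ as $r\to0$. We call $f$ a \emph{symbol} if $|\nabla^jf|\le C_jx^{-1-j/2}$ on $\{x>0\}$ for all $j$, and we call the $C_j$ its symbol constants.

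\begin{lem}\label{tame}
Let $Z\subset\R$ be closed, $t_0\in Z$, $t'\le t_0+1$, and $\rho=x+\dist(t,Z)^{1/2}$. Let $f$ be a smooth solution of \eqref{sphere} on the part of $\Sigma\times[t_0,t']$ where $\rho>0$. Suppose that $\cN_\rho(f)\le K$ and that $f(t_0)$ is a symbol. Then
\begin{equation}\label{frozen}
|\nabla^jf|\le C_j'\rho^{-1-j/2},\qquad |\nabla^j(f(t)-f(t_0))|\le C_j'(t-t_0)x^{-3-j/2},
\end{equation}
where $C_j'$ depends only on $K$ and the symbol constants of $f(t_0)$.
\end{lem}

\begin{proof}
At a point with weight $\rho_0$, take the backward cylinder of radius $\kappa\sqrt{\rho_0}$, where $\kappa$ is a small universal constant. On it, $\rho$ is comparable to $\rho_0$. After dilation, $\rho_0f$ has four bounded space derivatives and, by the equation, a bounded time derivative. Thus $h^2$ is Lipschitz and bounded below. If the cylinder meets $t=t_0$, then $x$ is comparable to $\rho_0$ on it, and the symbol bounds control the initial value. Repeated Schauder estimates give the first inequality. The equation then gives $|\partial_t\nabla^jf|\le C\rho^{-3-j/2}$, which implies the second.
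\end{proof}

\begin{lem}\label{radunique}
Let $f_1,f_2$ both solve \eqref{sphere}, or both solve \eqref{model}, smoothly on $\{x>0\}\times[t_0,t']$. Suppose that $h_i$ and $h_i^{-1}$ are bounded and $|\nabla^jf_i|\le C(1+x^{-1-j/2})$ for $j\le4$. If $f_1(t_0)=f_2(t_0)$, then $f_1=f_2$.
\end{lem}

\begin{proof}
The set $\{x=0\}$ has codimension $24$, so $f_i$ is locally bounded in $H^4$. Put $w=f_1-f_2$ and $v=\int_{t_0}^tw\,ds$. Equation \eqref{sphere} reads $\partial_t(f/h)=-\cP f$, and $f_1/h_1-f_2/h_2=w/(h_1h_2)$. Thus $w=-h_1h_2\cP v$, and
\[
\frac d{dt}\int_\Sigma v\,\cP v=-2\int_\Sigma\frac{w^2}{h_1h_2}\le0 .
\]
Hence $v=0$.

For \eqref{model} we have $w=-h_1h_2Bq$ with $q=Bv$. Let $\zeta=e^{-\sqrt{1+x}}$. Using $\int\zeta|\nabla q|^2\le\eps\int\zeta|Bq|^2+C_\eps\int\zeta q^2$, we obtain
\[
\frac12\frac d{dt}\int\zeta q^2=-\int h_1h_2B(\zeta q)Bq\le C\int\zeta q^2 .
\]
So $q=0$ and $w=0$.
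\end{proof}

\subsection{Initial value problem for nearly conical data}
In this subsection $\rho=x+\sqrt t$. A constant function $h=c$ describes a K\"ahler cone. The point of the next lemma is that its conclusion does not depend on the constants in its hypothesis.

\begin{lem}\label{expander}
Let $f$ solve \eqref{model} for $0\le t\le1$, smoothly where $\rho>0$. Suppose that $h$, $h^{-1}$ and all $\rho^{1+j/2}|\nabla^jf|$ are bounded, and that $h(\cdot,0)\equiv c\in[\Lambda^{-1},\Lambda]$. Then $\cN_\rho(f)\le K_0(\Lambda)$.
\end{lem}

\begin{proof}
By Lemma \ref{radunique}, $f(x,t)=\lambda f(\lambda x,\lambda^2t)$ for $0<\lambda\le1$. Hence $h=W(x/\sqrt t)$. We have $D^j(W-1)=O(x)$ at zero, and integration of the equation in time gives $D^j(W-c)=O(x^{-2})$ at infinity. These facts justify the integrations by parts below. All constants below depend only on $\Lambda$ and the order of differentiation.

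Put $Q=x^{1-n}(x^n(W-1))''$. The equation $\partial_t(1/h)=xB^2f$ gives $Q''=-\frac12(1/W)'$. Since $Q'\to0$ at infinity,
\begin{equation}\label{ode}
Q'=\frac12\Big(\frac1c-\frac1W\Big),\qquad W(x)=1+x\int_0^1(1-s)s^{n-1}Q(sx)\,ds .
\end{equation}
Also $x^2Q'=P(D)(W-1)$, where
\[
P(D)=(D-1)(D+9)(D+10)=D^3+18D^2+71D-90 .
\]
Fix a smooth monotone $W_0$ equal to $1$ for $x\le1$ and to $c$ for $x\ge2$, and put $z=W-W_0$. Then
\begin{equation}\label{zeq}
-P(D)z+\frac{x^2}2\Big(\frac1{W_0}-\frac1W\Big)=q,
\end{equation}
where $q=P(D)(W_0-1)+\frac{x^2}2(W_0^{-1}-c^{-1})$ satisfies $|D^jq|\le C\min(x^2,1)$. Take integrals and $L^2$ norms with respect to $dx/x$. Then $-\int zP(D)z=18\|Dz\|^2+90\|z\|^2$. Multiplying \eqref{zeq} by $z$ and using Young's inequality, we find
\[
\|Dz\|^2+\|z\|^2+\int\frac{x^2z^2}{4WW_0}\le\int\frac{WW_0q^2}{x^2}\le C(1+\sup|z|).
\]
Since $\sup z^2\le\|Dz\|^2+\|z\|^2$, the left side is bounded. In particular $W\le C$ and $\|xz\|\le C$.

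We next bound $W$ from below. For large $x$ we have $z(x)^2\le2\|z\|_{L^2[x,\infty)}\|Dz\|\le C/x$, so $W\ge c/2$ there. On a compact interval of $(0,\infty)$, the last estimate bounds $1/W$ in $L^1$. Equation \eqref{zeq} then bounds the third derivative of $W$ in $L^1$, hence $W$ in $C^2$. A Lipschitz bound for $W$ and an $L^1$ bound for $1/W$ give a positive lower bound on that interval. Finally $|Q(1)|\le C$ and $Q'\le1/(2c)$, so $Q\ge-C$ on $[0,1]$. By \eqref{ode}, $W\ge1-Cx$ there. Thus $W\ge C^{-1}$ everywhere.

Now \eqref{ode} bounds all derivatives of $(W-1)/x$ on $[0,2]$, by induction. Suppose that $\sup|D^iz|$ and $\|xD^iz\|$ are bounded for $i<j$. Differentiating \eqref{zeq} gives
\[
-P(D)D^jz+\frac{x^2}{2W^2}D^jz=q_j,\qquad |q_j|\le|D^jq|+Cx^2\sum_{i<j}|D^iz| .
\]
Thus $\|q_j/x\|\le C$. Multiplication by $D^jz$ bounds $\|D^{j+1}z\|+\|D^jz\|+\|xD^jz\|$, and hence $\sup|D^jz|$. So all $D^jW$ are bounded, which proves the lemma.
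\end{proof}

\begin{prop}\label{restart}
For each $\Lambda\ge2$ there is $K=K(\Lambda)>2\Lambda$ with the following property. Given a sequence of symbol constants, there is $\delta_1>0$ such that the following holds for every $x_0\in(0,\frac12]$. Let $f_*$ be a symbol on $\Sigma$ with these constants, $\cN_x(f_*)\le\Lambda$, and
\begin{equation}\label{slow}
|h_*(x)-h_*(x')|\le\delta_1\quad\text{whenever }0<x\le x_0,\ x\le x'\le2x .
\end{equation}
Then \eqref{sphere} has a solution on $[0,\delta_1x_0^2]$ with initial value $f_*$, smooth where $\rho>0$, and satisfying $\cN_\rho(f)\le K$.
\end{prop}

\begin{proof}
Take $K>\max(2\Lambda,K_0(2\Lambda))$. Fix a cutoff $\chi_0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\nu$, the function $\chi_0(\log x/\log\nu)f_*$ is smooth on $\Sigma$. It satisfies the hypotheses with $2\Lambda$, $2\delta_1$, and symbol constants independent of $\nu$. It suffices to prove $\cN_\rho<K$ for such smooth data. Indeed, Lemma \ref{tame} then continues the solution and allows us to let $\nu\to0$.

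If no $\delta_1$ works, there are smooth data with constants $\delta_{1,i}\to0$ and radii $x_{0,i}$, and first times $0<T_i\le\delta_{1,i}x_{0,i}^2$ at which $\cN_\rho=K$, say at $x_i$. Lemma \ref{tame} applies uniformly on $[0,T_i]$. If $x_i/\sqrt{T_i}\to\infty$ along a subsequence, then \eqref{frozen} gives $K\le2\Lambda+o(1)$, which is impossible.

Otherwise rescale at scale $\sqrt{T_i}$. Since $x_{0,i}/\sqrt{T_i}\to\infty$, condition \eqref{slow} shows that a subsequence of the initial functions $\hat h$ converges on $\{x>0\}$ to a constant in $[(2\Lambda)^{-1},2\Lambda]$. The limit solution satisfies the hypotheses of Lemma \ref{expander}, yet has $\cN_\rho=K$ somewhere at time $1$. This is a contradiction.
\end{proof}

\subsection{Nonhomogeneous problem}
The linearization of \eqref{model} at $\bar f$ is
\[
\cL=\partial_\tau+\bar h^2B^2+2x\bar h(B^2\bar f),\qquad 0\le\tau<1 .
\]
Let $X$ be the space of continuous radial functions on $\R^{24}$ vanishing at infinity, with the supremum norm $\|\cdot\|$. On compact subintervals of $[0,1)$ the coefficients of $\cL$ are bounded with all derivatives. So $\cL$ has bounded evolution operators $S(\tau,s)$ on $X$ \cite{Ei,Fr}. Solutions of $\cL v=g$ are understood through Duhamel's formula.

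\begin{prop}\label{linear}
There are $\gamma\in(0,1)$, a finite dimensional space $E\subset X\cap C_c^\infty$, and a linear map $(e,g)\mapsto\beta(e,g)\in E$ with the following properties. The map is defined for $e\in X$ and continuous $g:[0,1)\to X$ with
\[
\|g\|_*:=\sup_\tau(1-\tau)^{(3-\gamma)/2}\|g(\tau)\|<\infty .
\]
The solution of $\cL v=g$, $v(0)=e+\beta(e,g)$, satisfies
\begin{equation}\label{lin}
\|\beta(e,g)\|+\sup_\tau(1-\tau)^{(1-\gamma)/2}\|v(\tau)\|\le C(\|e\|+\|g\|_*).
\end{equation}
On sets where $\|g\|_*$ is bounded, $\beta$ is continuous for convergence of $e$ in $X$ and uniform convergence of $g$ on compact subintervals of $[0,1)$.
\end{prop}

\begin{proof}
For $0<\lambda<\frac12$ define $(\cT e)(x)=\lambda\big(S(1-\lambda^2,0)e\big)(\lambda x)$. Choose a cutoff $\zeta$ supported in $\{x<1,\ \tau>\frac12\}$ and equal to $1$ near $(x,\tau)=(0,1)$. The operator $\tilde\cL=(1-\zeta)\cL+\zeta(\partial_\tau+B^2)$ has uniformly smooth bounded coefficients up to $\tau=1$. Its evolution operators therefore satisfy $\|\tilde S(\tau,0)\|\le C_0$ for all $\tau<1$.

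For $\|e\|\le1$, the functions $(\cL-\tilde\cL)\tilde S(\cdot,0)e$ have a common compact support and are bounded in $C^1$ on $[0,1-\lambda^2]$. By Duhamel's formula, $S(1-\lambda^2,0)-\tilde S(1-\lambda^2,0)$ is compact. Thus the essential spectral radius of $\cT$ is at most $C_0\lambda$.

Fix $\lambda$ with $C_0\lambda<1$. Choose $\gamma\in(0,1)$ so that $\lambda^\gamma>C_0\lambda$ and $\cT$ has no spectrum of modulus $\lambda^\gamma$. The spectral projection $\Pi$ for the exterior of this circle has finite rank. For some $\mu_-<\lambda^\gamma<\mu_+$,
\[
\|\cT^j(1-\Pi)\|\le C\mu_-^j,\qquad \|\cT^{-j}\Pi\|\le C\mu_+^{-j}.
\]
By density we may choose $E\subset X\cap C_c^\infty$ so that $\Pi:E\to\Pi X$ is an isomorphism.

Put $v_j(x)=\lambda^jv(\lambda^jx,1-\lambda^{2j})$. Self-similarity of $\bar f$ and Duhamel's formula give $v_{j+1}=\cT v_j+g_j$. Here $g_j$ depends linearly on the restriction of $g$ to $[1-\lambda^{2j},1-\lambda^{2j+2}]$, and $\|g_j\|\le C\lambda^{\gamma j}\|g\|_*$. Define $\beta\in E$ by
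\[
\Pi(e+\beta)=-\sum_{j\ge0}\cT^{-j-1}\Pi g_j .
\]
Then
\begin{align*}
\Pi v_j&=-\sum_{i\ge j}\cT^{j-1-i}\Pi g_i,\\
(1-\Pi)v_j&=\cT^j(1-\Pi)v_0+\sum_{i<j}\cT^{j-1-i}(1-\Pi)g_i .
\end{align*}
Hence $\|v_j\|\le C\lambda^{\gamma j}(\|e\|+\|g\|_*)$. One more use of Duhamel's formula covers the intermediate times and gives \eqref{lin}. Continuity follows from the geometric convergence of the series defining $\beta$.
\end{proof}

\section{Failure of smoothness when $t>0$}\label{fail}

We choose three small numbers $\eps,\sigma,\theta$, in this order, each small in terms of the preceding ones. Put
\[
b=\eps^{-1},\qquad r_k=\theta^k,\qquad s_k=\sigma r_k^2,\qquad t_k=s_k+r_k^2 .
\]
Unless stated otherwise, constants $C$ are independent of $\eps,\sigma,\theta$ and of the indices and parameters below.

\subsection{The initial data}
Let $\bB=\{a\in E:\|a\|\le\eps\}$. For small $\eps$, all elements of $E$ vanish for $x\ge b$. Fix $\Theta\in C_c^\infty(1,2)$ with integral $1$, and let $\chi_0$ be as in Proposition \ref{restart}. For $a\in\bB$ set
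\[
G_a(x)=\chi_0\Big(\frac{\log x}{2\log b}\Big)\Big(\frac1{H(x)+xa(x)}-1\Big)-\frac{c_a}{(\log b)^2}\,\Theta\Big(\frac{\log x}{(\log b)^2}\Big),
\]
where $c_a=O(\log b)$ is determined by
\begin{equation}\label{balance}
\int_0^\infty G_a(x)\frac{dx}x=0 .
\end{equation}
Then $G_a$ is smooth and vanishes for $x\ge L:=e^{2(\log b)^2}$. Moreover
\[
1+G_a\ge C^{-1},\qquad |D^jG_a|\le C_j\min(x,1),\qquad |DG_a|\le\frac C{\log b}\ \text{ for }x\ge b .
\]

For $\ba=(a_1,\dots,a_J)\in\bB^J$, define $f_\ba\in C^\infty(\Sigma)$ by
\begin{equation}\label{data}
\frac1{h_\ba}=1+(1-x)\sum_{k=1}^JG_{a_k}(x/r_k).
\end{equation}
For $Lr_{k+1}\le x\le Lr_k$, the right side is $1+G_{a_k}(x/r_k)+O(L\theta)$, and likewise for all $D$-derivatives. When $k=J$ this holds for all $x\le Lr_J$. Also $f_\ba=0$ for $x\ge L\theta$. Thus the $f_\ba$ have uniform symbol constants, and
\begin{equation}\label{slowdata}
|Dh_\ba|\le C/\log b\quad\text{for }br_{k+1}\le x\le2\eps r_k\text{ and for }x\le2\eps r_J .
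\end{equation}

Fix $\Lambda$, independent of $\eps,\sigma,\theta$, such that
\[
\cN_{2x}(f_\ba)\le\Lambda-1,\qquad \cN_{x+\sqrt{1-\tau}}(\bar f)\le\Lambda-1,
\]
and let $K=K(\Lambda)$. From now on
\[
Z=\{0\}\cup\{t_k:k\ge1\},\qquad \rho=x+\dist(t,Z)^{1/2}.
\]
We start \eqref{sphere} from $f_\ba$ at time $t_{J+1}$. A solution is \emph{controlled} if it is smooth where $\rho>0$ and $\cN_\rho\le K$. Lemma \ref{tame} gives the same constants $C'_j$ for all controlled solutions, however many times of $Z$ they have passed. Let $\delta_1$ be given by Proposition \ref{restart} for these symbol constants. By \eqref{frozen}, controlled solutions satisfy
\begin{equation}\label{far}
x^{1+j/2}|\nabla^j(f-f_\ba)|\le C\eps^2\qquad(x\ge br_k,\ t\le t_k,\ j\le4).
\end{equation}

\subsection{Selection of the parameters}
For a fixed $k\le J$, let $\hat f$ be the rescaling \eqref{rescale} at scale $r_k$, with time $\tau=(t-s_k)/r_k^2$. Let $\chi$ be a cutoff equal to $1$ for $x\le2b$ and to $0$ for $x\ge3b$, with $|\nabla^j\chi|\le C_jb^{-j/2}$. Put
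\[
w=\hat f-\bar f,\qquad m(\tau)=\eps^{-1}\sup_{0\le s\le\tau}(1-s)^{(1-\gamma)/2}\|\chi w(s)\| .
\]
We need two lemmas, whose proofs are given in Section \ref{lemmas}.

\begin{lem}\label{approach}
If the solution is controlled up to time $s_k$, then
\[
\|w(0)-a_k\|_{C^5(\{x\le4b\})}\le\eps^5 .
\]
\end{lem}

\begin{lem}\label{trap}
Suppose the solution is controlled up to time $s_k$. As long as $\tau<1$ and $m(\tau)\le3$, it continues smoothly, is controlled, and satisfies
\begin{gather*}
\cN_{x+\sqrt{t_k-t}}(f)\le\Lambda,\qquad |\hat h-\bar h|\le C\eps\ \text{ for }x\le3b,\\
\|\cL(\chi w)(\tau)\|\le C\eps^2(1-\tau)^{(\gamma-3)/2}.
\end{gather*}
\end{lem}

\begin{prop}\label{finite}
For every $J$ there is $\ba\in\bB^J$ whose solution is controlled on $[t_{J+1},t_1]$ and has $m(\tau)\le1$ for all $\tau<1$ and all $k\le J$.
\end{prop}

\begin{proof}
We define closed sets $A_{J+1}=\bB^J\supset A_J\supset\dots\supset A_1$ by downward induction. For $1\le k\le J$ and $\ba\in A_{k+1}$, the solution will be controlled up to $t_{k+1}$, and $f(t_{k+1})$ will satisfy the hypotheses of Proposition \ref{restart} with $x_0=\eps r_k$. For $k=J$ this follows from \eqref{slowdata}.

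Let $\ba\in A_{k+1}$, and require $\sigma\le\delta_1\eps^2$. Proposition \ref{restart} continues the solution to time $s_k$. The two pieces fit smoothly on $\{x>0\}$, since both solve the equation there. As $\rho\le x+\sqrt{t-t_{k+1}}$, the continued solution is controlled. Compactness from Lemma \ref{tame} and uniqueness from Lemma \ref{radunique} show that $f(s_k)\in C^\infty(\Sigma)$ depends continuously on $\ba\in A_{k+1}$.

By Lemma \ref{approach}, $m(0)<2$. Fix a continuous $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Set
\[
e=\chi w(0)-a_k,\qquad g=\psi(m)\,\cL(\chi w),\qquad \beta_k(\ba)=\beta(e,g),
\]
where $g$ is extended by zero once $m$ reaches $3$. The two lemmas give $\|e\|+\|g\|_*\le C\eps^2$. By \eqref{lin}, $\beta_k(\ba)\in\bB$.

The map $\beta_k$ is continuous on $A_{k+1}$. Indeed, smooth solutions depend continuously on their data on compact time intervals. If $m$ reaches $3$ at some time for one parameter, then for nearby parameters $\psi(m)$ is small from that time on, because $m$ is nondecreasing. Together with the bound in Lemma \ref{trap}, this shows that $g$ varies continuously on compact subintervals of $[0,1)$. Proposition \ref{linear} now applies.

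Define the closed set $A_k=\{\ba\in A_{k+1}:a_k=\beta_k(\ba)\}$. For $\ba\in A_k$, the function $\chi w$ agrees with the solution $v$ in Proposition \ref{linear} as long as $m\le2$. Then \eqref{lin} gives $m\le C\eps\le1$. So $m\le1$ for all $\tau<1$, and the solution is controlled up to $t_k$.

At time $t_k$ it is a symbol with constants $C'_j$, and $\cN_x(f)\le\Lambda$ by Lemma \ref{trap}. Since $\bar h\to c_*$ as $\tau\to1$, that lemma also gives $|h-c_*|\le C\eps$ for $0<x\le2br_k$. For $x\ge br_k$ we use \eqref{far} and \eqref{slowdata}. If $k\ge2$, these estimates give \eqref{slow} with $x_0=\eps r_{k-1}$, provided $C/\log b\le\delta_1$. This completes the induction.

Extend each $\beta_k$ continuously to a map $\bB^J\to\bB$, using Tietze's theorem and the convexity of $\bB$. By Brouwer's theorem, $(\beta_1,\dots,\beta_J)$ has a fixed point. It lies in $A_{J+1}$, hence successively in $A_J,\dots,A_1$.
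\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
First let $Y$ be a point. Let $J\to\infty$ in Proposition \ref{finite}. By Lemma \ref{tame} and a diagonal argument we obtain parameters $a_k\in\bB$, $k\ge1$, and a controlled solution $f$ on $[0,t_1]$. Its initial value is \eqref{data} with $J=\infty$, and $m\le1$ for every $k$.

Define $V_a$ by $xV_a''=G_a$ and $V_a=0$ for $x\ge L$. By \eqref{balance}, $|V_a'(x)|\le C_\eps\min(x,1)$. Set
\[
U_0=U_*+\sum_{k\ge1}r_kV_{a_k}(x/r_k).
\]
Then $U_0''=1/(x(1-x)h(x,0))$. At a given $x$, only terms with $r_k>x/L$ contribute to $U_0'-U_*'$, and their sum is dominated by a geometric series and finitely many bounded terms. So $U_0'-U_*'$ is bounded.

Let $u_0$ be the corresponding potential. It is smooth away from $p$, and it vanishes where $x\ge L\theta$. Put $x_*=|z|^2/(1+|z|^2)$. Since
\[
\log\frac{x_*}{1-x_*}=\log|z|^2=U_0'(x)=\log\frac x{1-x}+O(1),
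\]
the ratios $x/x_*$ and $(1-x)/(1-x_*)$ are bounded above and away from zero. The eigenvalues of $\omega_{u_0}$ relative to $\omega$ are
\[
\frac x{x_*}\qquad\text{and}\qquad\frac{x(1-x)h}{x_*(1-x_*)} .
\]
So the two metrics are uniformly equivalent. Also $\Phi'=x$ and $\Phi''=x(1-x)h$ are $O(|z|^2)$ near $p$. Hence the real Hessian of $u_0$ is bounded, and $u_0\in C^{1,1}$.

Define $U(t)$ by integrating \eqref{Uflow} in time from $U_0$. The integrand is bounded by $C\dist(t,Z)^{-1/2}$, which is integrable because the $t_k$ decrease geometrically. Thus $U$ is continuous on $[0,1]\times[0,t_1]$. Equation \eqref{sphere} gives $(U-U_*)''=-f/h$ on $(0,1)$, so $U(t)-U_*\in C^\infty[0,1]$ for $t\notin Z$. The Legendre transform preserves uniform distances. We therefore obtain a continuous $\varphi$ with $\varphi(0)=u_0$, which is a smooth Calabi flow for $t\notin Z$.

By \eqref{Uflow} and \eqref{rescale}, $R_\varphi(p)=110(1-f(0,t))=-110\,r_k^{-1}\hat f(0,\tau)$. Since $|w(0,\tau)|\le\eps(1-\tau)^{(\gamma-1)/2}$,
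\[
R_{\varphi(t)}(p)\sim-110H'(0)\,(t_k-t)^{-1/2}\qquad\text{as }t\uparrow t_k .
\]

For general $Y$, add the smooth short time flow on $Y$ starting from the zero potential, and discard finitely many $t_k$. Finally, a smooth solution on $(0,T)$ tending to $u_0$ in $d_2$ would coincide with $\varphi$, by Lemma \ref{unique}. Its scalar curvature would be unbounded near each $t_k<T$, which is absurd.
\end{proof}

\subsection{Proofs of the two lemmas}\label{lemmas}

\begin{proof}[Proof of Lemma \ref{approach}]
Consider \eqref{model} with initial value given by $1/h=1+G_a$. This initial $f$ is smooth, has compact support, and equals $F+a$ for $x\le4b$. In terms of $(1+x)f$, the equation is quasilinear parabolic on $\R^{24}$ with bounded smooth coefficients. Standard local existence gives a solution $f^a$ with $(1+x)f^a$ bounded with all derivatives, on a time interval independent of $a\in\bB$. Choose $\sigma<\frac12$ within this interval and so small that
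\[
\|f^a(\sigma)-F-a\|_{C^5(\{x\le4b\})}\le\tfrac12\eps^5\qquad\text{for all }a\in\bB .
\]

Suppose the lemma fails along a sequence $\theta\to0$, with arbitrary $J$, $k$, $\ba$, and with $a_k\to a$. Rescale at scale $r_k$ with time origin $0$. The starting times tend to $0$, the rescaled weights tend to $x+\sqrt t$ for $t\le\sigma$, and the rescaled initial values tend to $f^a(0)$ on $\{x>0\}$. By \eqref{frozen}, a subsequence converges to a solution of \eqref{model} on $[0,\sigma]$ with this initial value. The convergence is smooth for $t>0$, including at $x=0$. By Lemma \ref{radunique} the limit is $f^a$. This contradicts the choice of $\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{trap}]
Write $\rho'=x+\sqrt{t_k-t}\ge\rho$. At time $s_k$, Lemma \ref{approach} and \eqref{far} give $\cN_{\rho'}(f)\le\Lambda<K$. Consider an interval starting at $s_k$ on which $\cN_{\rho'}(f)\le K$ and $m\le3$. The solution is controlled there, so Lemma \ref{tame} allows continuation. It suffices to prove the stated estimates on such an interval. For $x\ge br_k$ we have $\rho'\le2x$, and $\cN_{\rho'}(f)\le\Lambda$ follows from \eqref{far}.

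For the remaining region use the rescaled variables, and put $\varrho=x+\sqrt{1-\tau}$. On $\{x\le4b\}$ we have $|\nabla^j\hat f|\le C\varrho^{-1-j/2}$ for $j\le4$, hence $|\partial_\tau\hat f|\le C\varrho^{-3}$. The same bounds hold for $\bar f$. Lemma \ref{approach} gives
\begin{equation}\label{init}
|\nabla^jw(0)|\le C\eps(1+x)^{-1-j/2},\qquad j\le5 .
\end{equation}
For $b\le x\le4b$, integration in time gives $|w|\le\eps^5+Cb^{-3}$. Together with $m\le3$, this yields $|w|\le C\eps(1-\tau)^{(\gamma-1)/2}$ for all $x\le4b$.

The function $w$ solves the linear equation
\begin{equation}\label{weq}
\partial_\tau w+\hat h^2B^2w+x(\hat h+\bar h)(B^2\bar f)w=0 .
\end{equation}
Its coefficients have scale invariant Lipschitz bounds on backward cylinders of radius $\kappa\sqrt\varrho$, for a small fixed $\kappa$. Schauder estimates, with \eqref{init} on cylinders meeting $\tau=0$, give
\begin{equation}\label{wder}
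|\nabla^jw|\le C\eps(1-\tau)^{(\gamma-1)/2}\varrho^{-j/2}\qquad(x\le3b,\ j\le4).
\end{equation}
Since $|xB^2\bar f|\le C\varrho^{-2}$, it follows that
\[
|\partial_\tau w|\le C\eps(1-\tau)^{(\gamma-1)/2}\varrho^{-2}\le C\eps(1-\tau)^{\gamma/2-1}\varrho^{-1}.
\]
The time factor is integrable, and $\varrho$ decreases with $\tau$. Hence $|w|\le C\eps/\varrho$, and $|\hat h-\bar h|=x|w|\le C\eps$, for $x\le3b$.

A second application of Schauder estimates gives $\varrho^{1+j/2}|\nabla^jw|\le C\eps$ for $x\le2b$ and $j\le4$. So $\cN_\varrho(\hat f)\le\Lambda-1+C\eps$ there. For small $\eps$ and $\theta$ this gives $\cN_{\rho'}(f)\le\Lambda$ in the remaining region.

Finally, \eqref{weq} can be written as
\[
\cL w=-(\hat h^2-\bar h^2)B^2w-x(\hat h-\bar h)(B^2\bar f)w .
\]
By \eqref{wder}, this is bounded by $C\eps^2(1-\tau)^{(\gamma-3)/2}$ for $x\le3b$. The commutator $[\cL,\chi]w$ is supported in $2b\le x\le3b$, where $|\nabla^jw|\le Cb^{-1-j/2}$. It is therefore bounded by $Cb^{-3}=C\eps^3$. This proves the last estimate.
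\end{proof}

\section{Smoothness on Riemann surfaces}\label{curves}

The argument combines Theorem \ref{exist} with concentration estimates of the kind used in \cite{Ch1,Sw}.

\begin{proof}[Proof of Theorem \ref{surface}]
We may assume that $\omega$ has constant curvature, so that $0$ is a stationary solution. Choose smooth potentials $u_i\to u_0$ in $d_2$. Their flows $\varphi_i$ exist for all time \cite{Chr,Ch1}. By contraction they converge in $d_2$, uniformly in time, to a continuous path $\varphi$ starting at $u_0$. Also $d_2(0,\varphi_i(t))\le C$.

Fix $i$ and write $\omega_{\varphi_i}=e^v\omega$. With $\Delta$ the complex Laplacian of $\omega$, we have $-\Delta v=Re^v-\underline R$. The K-energy and the Calabi energy are
\[
\cK=\int ve^v\omega+\frac{\underline R}2\int\varphi_i\Delta\varphi_i\,\omega,\qquad \mathcal C=\int(R-\underline R)^2e^v\omega .
\]
The second term of $\cK$ is bounded by \eqref{darvas}, so $\cK\ge-C$. Along the flow, $\cK'=-\mathcal C$ and $\mathcal C$ is nonincreasing. Chen's inequality \cite{Ch2} gives $\cK\le d_2(0,\varphi_i)\sqrt{\mathcal C}$. Thus $\cK'\le-\cK^2/C$ wherever $\cK>0$, and so $\cK(t)\le C/t$. At any fixed time $t_0>0$ we conclude that
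\[
\int ve^v\omega+\int R^2e^v\omega\le C(t_0),
\]
independently of $i$.

The first bound makes $e^v$ uniformly integrable. By the second bound and the Cauchy--Schwarz inequality, $|\Delta v|$ has uniformly small mass on small balls. Green's formula and Jensen's inequality, as in Brezis--Merle \cite{BM}, then give $\int e^{3|v-\bar v|}\omega\le C$, where $\bar v$ is the mean of $v$. Since $\int e^v\omega=\int\omega$, the mean is bounded. Hence $Re^v=(Re^{v/2})e^{v/2}$ is bounded in $L^{3/2}$, and $v$ is bounded in $W^{2,3/2}\subset C^{2/3}$.

Therefore $\omega_{\varphi(t_0)}$ is a continuous positive metric. Theorem \ref{exist} gives a smooth solution starting from $\varphi(t_0)$ at time $t_0$, and this solution extends to all later times. By contraction it is the limit of the $\varphi_i$, so it equals $\varphi$. As $t_0$ was arbitrary, $\varphi$ is smooth for $t>0$. Uniqueness is Lemma \ref{unique}.
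\end{proof}

\end{document}
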